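\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainthm}{Theorem 1.1}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\PP{\mathbb{P}}
\newcommand\cP{\mathcal{P}}
\newcommand\cH{\mathcal{H}}
\newcommand\cR{\mathcal{R}}
\newcommand\abs[1]{\lvert#1\rvert}
\newcommand\norm[1]{\lVert#1\rVert}
\DeclareMathOperator{\Hom}{Hom}

\title{Deciding Epimorphisms onto Hyperbolic 3-Manifold Groups and Other Tame Relatively Hyperbolic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
It is shown to be decidable whether a given finitely presented group maps onto the fundamental group of a given orientable hyperbolic $3$-manifold. The algorithm applies to every toral relatively hyperbolic target whose finitely generated subgroups are relatively quasiconvex or virtual fibres, and hence also to limit groups.
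\end{abstract}

\section{Introduction}\label{sec:intro}

The word, conjugacy and membership problems are solvable for $3$-manifold groups, and so is the isomorphism problem for closed orientable $3$-manifolds \cite{AFW}. A natural next question is whether one can tell when a group is a quotient of another. For fundamental groups of closed oriented manifolds this is the first obstruction to a map of degree one.

Following Friedl and L\"oh \cite{FL}, the \emph{uniform epimorphism problem} onto a class of groups asks for an algorithm which decides, from finite presentations of an arbitrary group $A$ and of a group $G$ in the class, whether $A$ maps onto $G$. It is solvable for free targets \cite{Razborov}, for finite and abelian targets, and for further classes of virtually abelian targets \cite{FL,ESW}. It is unsolvable for nilpotent targets \cite{Remeslennikov} and for certain products of hyperbolic groups \cite{Tsouvalas}. It is also unsolvable for hyperbolic targets, as their rank cannot be computed \cite{BMS}.

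\smallskip
For hyperbolic $3$-manifold groups, Kapovich and Weidmann \cite{KW05} settled the case that $A$ is free and $G$ is torsion-free and word-hyperbolic. For general $A$ there are finiteness theorems. Delzant \cite{Delzant} showed that the homomorphisms to a hyperbolic group which do not factor through a free product have finitely many images up to conjugacy. Dahmani \cite{Dahmani06} extended this to relatively hyperbolic groups, excluding accidental parabolics; see also Weidmann and Weller \cite{WW}. The excluded homomorphisms come in infinite families with varying images, and a decision procedure has to deal with these families.

\smallskip
This paper does so with an idea of Carstensen \cite{Carstensen}, who gave a semi-algorithm that detects relatively quasiconvex subgroups. Quasigeodesics in the relative Cayley graph can be recognised locally, and long parabolic letters cannot be bypassed. Therefore a condition on words over an infinite alphabet has to be checked for short letters only, and its failure is witnessed by a short element. Here the same principle is applied to infinitely many subgroups at once. A finite check controls all members of a family except those which contain a new short element, and each such element removes one parameter from the family.

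A group $G$ is \emph{toral} if it is torsion-free and hyperbolic relative to a finite, possibly empty, collection of finitely generated non-cyclic abelian subgroups. A subgroup is a \emph{virtual fibre} if it contains the kernel of an epimorphism $G_0\to\Z$, where $G_0$ has finite index in $G$ and the kernel is finitely generated. (So subgroups of finite index may be virtual fibres.) A toral group is \emph{tame} if each finitely generated subgroup is relatively quasiconvex or a virtual fibre.

\begin{theorem}\label{thm:main}
There is an algorithm which, given finite presentations of a group $A$ and of a tame toral group $G$, decides whether there is an epimorphism $A\to G$, and returns one if there is.
\end{theorem}

\begin{corollary}\label{cor:main}
The uniform epimorphism problem is solvable onto each of the following classes:
\begin{enumerate}
\item finitely generated fundamental groups of complete orientable hyperbolic $3$-manifolds, whether closed, cusped or of infinite volume,
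\item limit groups,
\item torsion-free locally quasiconvex hyperbolic groups.
\end{enumerate}
\end{corollary}

By Linton \cite{Linton}, the last class contains all finitely generated torsion-free one-relator groups whose relator has primitivity rank different from $2$.

The first half of the algorithm does not need tameness. A \emph{template} $T$ is a finite graph whose edges carry constants or independent variables. It describes a set $\cH(T)$ of subgroups of $G$ (Definition~\ref{def:template}).

\begin{theorem}\label{thm:images}
Given finite presentations of a group $A$ and of a toral group $G$, one can compute templates $T_1,\ldots,T_m$ with
\[
\{h(A)\mid h\in\Hom(A,G)\}=\cH(T_1)\cup\ldots\cup\cH(T_m).
\]
\end{theorem}

Section~\ref{sec:prelim} collects the required facts about toral groups. Section~\ref{sec:templates} introduces templates and shows how to eliminate their variables. Section~\ref{sec:images} proves Theorem~\ref{thm:images} by making the shortening argument effective. Section~\ref{sec:algorithm} assembles the algorithm of the main theorem, and Section~\ref{sec:discussion} examines its assumptions.

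\section{Preliminaries}\label{sec:prelim}

This section fixes notation and recalls the results on which the algorithm is built.

Throughout, $G$ is a toral group with peripheral structure $\PP=\{P_1,\ldots,P_n\}$ and symmetric finite generating set $X$. Let $\cP$ be the disjoint union of the sets $P_i\setminus\{1\}$, and let $\Gamma$ be the Cayley graph of $G$ over $X\sqcup\cP$. Its metric and length function are $d$ and $\abs{\cdot}$. Those defined by $X$ alone are $d_X$ and $\abs{\cdot}_X$. Two $\cP$-edges are \emph{connected} if they are labelled in the same $P_i$ and lie in the same left coset of $P_i$.

The length of a path $\sigma$ is $\ell(\sigma)$, and $d(\sigma)$ is the distance between its endpoints. A path is a \emph{$(\lambda,c)$-quasigeodesic} if $\ell(\sigma)\leq\lambda d(\sigma)+c$ for all subpaths $\sigma$. The word \emph{computable} always allows a finite presentation of $G$ as part of the input.

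\begin{theorem}[Dahmani \cite{Dahmani08,Dahmani09}, Groves \cite{Groves1,Groves2}]\label{thm:basic}\hfill
\begin{enumerate}
\item One can compute bases of the $P_i$, a finite relative presentation, a linear bound for its relative Dehn function, and a hyperbolicity constant $\delta$ of $\Gamma$.
\item One can decide whether a universal sentence of group theory with constants holds in $G$.
\item $G$ is equationally Noetherian: every descending chain of solution sets of systems of equations in $G^m$ stabilises.
\item $G$ is CSA, i.e.\ its maximal abelian subgroups are malnormal. Every abelian subgroup is cyclic or conjugate into some $P_i$.
\end{enumerate}
\end{theorem}

We take $\delta\geq1$ so large that geodesic triangles are $\delta$-thin and the four-point inequality holds with constant $\delta$. Being CSA is a universal property, and it makes commutation transitive on non-trivial elements. Fix $1\neq a_i\in P_i$. Then $P_i$ is the centraliser of $a_i$. In particular, the word problem and membership in $P_i$ are decidable.

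\begin{theorem}[Osin \cite{Osin}, Lemma~2.27 and Thm.~3.23]\label{thm:osin}
There are computable constants $M$ and $\varepsilon(\lambda,c)$ with the following properties.
\begin{enumerate}
\item If a $\cP$-edge of a closed path of length $l$ is connected to no other edge of that path, then its label has $X$-length at most $Ml$.
\item If a geodesic $q$ and a $(\lambda,c)$-quasigeodesic $p$ have the same endpoints, then each vertex of $q$ is within $d_X$-distance $\varepsilon(\lambda,c)$ of a vertex of $p$.
\end{enumerate}
\end{theorem}

The second statement is usually made for paths without backtracking. Backtracking can be removed from $p$ without adding vertices or worsening the constants. For this and for computability see \cite[Thms.~2.6 and 2.8]{Carstensen}.

We also use the \emph{local-to-global principle} \cite[Ch.~3]{CDP}. From $\lambda_0,c_0$ one can compute $l_0,\lambda,c$ such that a path is a $(\lambda,c)$-quasigeodesic as soon as its subpaths of length at most $l_0$ are $(\lambda_0,c_0)$-quasigeodesics. We always take $l_0\geq\lambda+c$. A quasigeodesic is at computably bounded Hausdorff distance from any geodesic with the same endpoints.

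The next two lemmas are standard. Their proofs are included because the constants have to be computable.

\begin{lemma}\label{lem:acyl}
For each $r$ there are computable $R(r),N(r)$ such that, whenever $x,y\in\Gamma$ and $d(x,y)\geq R(r)$, at most $N(r)$ elements of $G$ move both $x$ and $y$ by at most $r$.
\end{lemma}

\begin{proof}
After increasing $r$ we may assume that $r$ is an integer and $x,y$ are vertices. Let $\varepsilon=\varepsilon(1,2r)$. Fix a geodesic $q$ from $x$ to $y$, and a vertex $z$ of $q$ further than $r+\varepsilon$ from both ends. If $g$ moves $x$ and $y$ by at most $r$, then $[x,gx]\,gq\,[gy,y]$ is a $(1,2r)$-quasigeodesic. So $d_X(z,gz')\leq\varepsilon$ for a vertex $z'$ of $q$ with $d(z,z')\leq r+\varepsilon$. This leaves a computably bounded number of possibilities for $g$.
\end{proof}

\begin{lemma}\label{lem:shift}
There is a computable integer $\kappa$ such that the following holds for all $r\geq1$, all $x,y,w,g'\in G$ and all $g\in G\setminus\{1\}$.
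\begin{enumerate}
\item If $d(x,y)\geq\kappa r$ and both $g$ and $g'$ move $x$ and $y$ by at most $r$, then $[g,g']=1$, and $2d(zx,y)\leq d(x,y)$ for some $z\in\langle g\rangle$.
\item If $g$ moves $x,y,w$ by at most $r$, then one of the three Gromov products of these points is at most $\kappa r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Below, $O(r)$ is a computable multiple of $r$ that does not depend on $\kappa$, and $\kappa$ is large compared with these multiples. Let $\gamma\colon[0,l]\to\Gamma$ be a geodesic from $x$ to $y$, where $l\geq\kappa r$. By thinness of quadrilaterals there is a computable $\delta'\geq\delta$, depending only on $\delta$, with the following property. An element $f$ that moves $x$ and $y$ by $O(r)$ has a \emph{shift} $s$ with $\abs{s}=O(r)$ and
\[
d(f\gamma(t),\gamma(t+s))\leq\delta'
\]
for all $t$ outside an $O(r)$-neighbourhood of $\{0,l\}$. Then $-s$ is a shift of $f^{-1}$. Put $m=N(9\delta')$. The elements $1,g,\ldots,g^m$ are distinct, so by Lemma~\ref{lem:acyl} some $f=g^{\pm i}$ with $1\leq i\leq m$ has shift $s>8\delta'$.

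1. The commutators $[g^i,g']$, $0\leq i\leq m$, move the middle third of $\gamma$ by at most $4\delta'$, so two of them agree. Thus a non-trivial power of $g$ commutes with $g'$, and so does $g$. Next, choose $t=O(r)$ and $k$ with $l-(t+ks)=O(r)$ such that the displayed estimate can be iterated $k$ times. Then $d(f^k\gamma(t),\gamma(t+ks))\leq k\delta'\leq l/8$. Hence $d(f^kx,y)\leq l/8+O(r)\leq l/2$.

2. Suppose all three products exceed $\kappa r$. Let $s_1=s$, $s_2$, $s_3$ be shifts of $f$ along $[x,y]$, $[y,w]$, $[w,x]$. Any two of these sides are $\delta$-close for length $\kappa r$ near their common corner, where they are oppositely oriented. So $\abs{s_1+s_2}$, $\abs{s_2+s_3}$ and $\abs{s_3+s_1}$ are at most $4\delta'$. This gives $\abs{s}\leq6\delta'$, a contradiction.
\end{proof}

A subgroup $K$ is \emph{relatively quasiconvex} with constant $\nu$ if all vertices of geodesics of $\Gamma$ between elements of $K$ are within $d_X$-distance $\nu$ of $K$. We call $K$ \emph{$\nu$-quasiconvex in $\Gamma$} if these geodesics lie within $d$-distance $\nu$ of $K$. The following is the toral case of Carstensen's theorem.

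\begin{theorem}[Carstensen \cite{Carstensen}, Thms.~1.1 and 2.8]\label{thm:carstensen}
There is a semi-algorithm which, given a finite set $X_K\subseteq G$, halts exactly when $K=\langle X_K\rangle$ is relatively quasiconvex. It then returns:
\begin{itemize}
\item a relative quasiconvexity constant,
\item generators of subgroups $O_j=K\cap g_jP_{i_j}g_j^{-1}$ which represent the $K$-conjugacy classes of infinite subgroups of the form $K\cap gP_ig^{-1}$, each class once,
\item constants for which $K$, with the word metric of $X_K\cup\bigcup_jO_j$, is quasiisometrically embedded in $\Gamma$.
\end{itemize}
\end{theorem}

\begin{lemma}\label{lem:cosets}
Given generators of a relatively quasiconvex subgroup $K$, one can decide membership in $K$. Given also $u,u'\in G$ and $i$, one can decide whether $K\cap uP_iu'^{-1}$ is empty, find an element if it is not, and compute generators of $K\cap uP_iu^{-1}$.
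\end{lemma}

\begin{proof}
Let $k=upu'^{-1}\in K$ with $p\in P_i$. A shortest word for $k$ over $X_K\cup\bigcup O_j$ has computably bounded length. Spell its letters from $X_K$ over $X$. Spell a letter from $O_j$ as $g_jqg_j^{-1}$, with $g_j$ written over $X$ and $q\in\cP$.

No two of the edges $q$ are connected. Otherwise there is a subword $oho'$ with $o\in O_j$, $o'\in O_{j'}$, $i_j=i_{j'}$ and $g_j^{-1}hg_{j'}\in P_{i_j}$. Then $hO_{j'}h^{-1}=O_j$, so $j=j'$ and $h\in O_j$, and the word is not shortest.

Close up the path with $upu'^{-1}$, where $u,u'$ are written over $X$. By Theorem~\ref{thm:osin}, all edges $q$ have computably bounded $X$-length, except at most one which is connected to $p$. Hence there is a computable finite set $\Phi\subseteq K$, containing $1$ and independent of $p$, such that $k\in\Phi$ or
\[
k=k_1ok_2,\qquad k_1,k_2\in\Phi,\quad o\in O_j,\quad k_1O_jk_1^{-1}\leq uP_iu^{-1}.
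\]
In the second case $k_1k_2\in uP_iu'^{-1}$. So the intersection is non-empty exactly when it meets $\Phi\cdot\Phi$. For $u=u'$ it is generated by its elements in $\Phi\cdot\Phi$ and those groups $k_1O_jk_1^{-1}$ which it contains. The same argument without the letter $p$ shows that an element $u$ of $K$ lies in a finite subset of $K$ computable from $u$.
\end{proof}

\section{Templates}\label{sec:templates}

Templates describe the infinite families of subgroups mentioned in the introduction. This section contains the three ways of simplifying them that are used in Section~\ref{sec:algorithm}.

\begin{definition}\label{def:template}
A \emph{template} is a finite connected graph $T$ with a base vertex and oriented edges of three kinds: \emph{constant} edges, each labelled by an element of $G$, \emph{parabolic} edges, each with a type $i\in\{1,\ldots,n\}$, and \emph{free} edges.

An \emph{instance} $\xi$ labels each parabolic edge of type $i$ by an element of $P_i$, and each free edge by an element of $G$. Reversed edges carry inverse labels. The labels of the closed paths at the base vertex form a subgroup $H(\xi)$, and $\cH(T)$ is the set of all these subgroups.

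Deleting the free edges leaves the \emph{pieces} of $T$. Deleting the parabolic edges as well leaves the \emph{constant components}. The \emph{constant group} at a vertex consists of the labels of closed constant paths at that vertex. The template is \emph{saturated} if, for each parabolic edge of type $i$, the constant groups at its two ends have the same intersection with $P_i$.
\end{definition}

The next lemma adapts the arguments of \cite[Lemmas~4.2 and 4.3]{Carstensen}; compare also Mart\'inez-Pedroza \cite{MP}. Call a path
\[
\gamma=W_0p_1W_1\ldots p_kW_k
\]
in $\Gamma$ \emph{$B$-reduced} if each $p_j$ is a $\cP$-edge of $X$-length greater than $B$ which is connected neither to $p_{j+1}$ nor to an edge of $W_{j-1}$ or $W_j$. The paths $W_j$ may be trivial. Subpaths of $B$-reduced paths are $B$-reduced.

\begin{lemma}\label{lem:long}\hfill
\begin{enumerate}
\item Let $\gamma$ be $B$-reduced with $B\geq2M\ell(\gamma)$. Then no $p_j$ is connected to another edge of $\gamma$. If $k\geq1$, then the label of $\gamma$ is not in $X\cup\{1\}$.
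\item There are computable $B,\lambda,c$, depending only on $G$, such that every $B$-reduced path with geodesic $W_0,\ldots,W_k$ is a $(\lambda,c)$-quasigeodesic. If $k\geq1$, then its label is not in $X\cup\{1\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Suppose $p_j$ is connected to an edge $s$, and choose such a pair as close together on $\gamma$ as possible. Some $p_m$ lies strictly between them. The subpath between $p_j$ and $s$ is closed up by at most one edge, which is connected to $p_j$. By Theorem~\ref{thm:osin}, $p_m$ is connected to another edge of this closed path. In either case there is a closer pair, a contradiction. If the label of $\gamma$ lies in $X\cup\{1\}$, close $\gamma$ up by at most one $X$-edge. Then $p_1$ violates Theorem~\ref{thm:osin}.

2. Let $l_0,\lambda,c$ be the local-to-global constants for $(3,0)$, and let $B=2Ml_0$. Consider a subpath $\sigma$ of length at most $l_0$ which contains $m$ of the edges $p_j$. Let $\tau$ be a geodesic with the same endpoints. By part 1 and Theorem~\ref{thm:osin}, these $m$ edges are connected to $m$ distinct edges of $\tau$. Hence $d(\sigma)\geq m$.

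If $\sigma=\sigma_1p_j\sigma_2$, then the edge of $\tau$ connected to $p_j$ shows that $d(\sigma)\geq d(\sigma_1)+d(\sigma_2)-1$. Induction on $m$ gives $d(\sigma)\geq\ell(\sigma)-2m$. Together these estimates yield $\ell(\sigma)\leq3d(\sigma)$, so $\gamma$ is a $(\lambda,c)$-quasigeodesic. If its label lies in $X\cup\{1\}$, then $\ell(\gamma)\leq\lambda+c\leq l_0$, and part 1 gives $k=0$.
\end{proof}

This permits the elimination of parabolic edges. The generic instances in the following proof are analogous to the wide Dehn fillings of Groves and Manning \cite{GM}.

\begin{proposition}\label{prop:parabolic}
Let $T$ be a saturated template without free edges whose constant groups are relatively quasiconvex. Let $K_0$ be the constant group at the base vertex. One can compute $\nu$ and a finite set $\cR(T)$ of templates without free edges such that:
\begin{enumerate}
\item each $T'\in\cR(T)$ has fewer parabolic edges than $T$, and $\cH(T')\subseteq\cH(T)$;
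\item each $H\in\cH(T)$ either lies in $\cH(T')$ for some $T'\in\cR(T)$, or is $\nu$-quasiconvex in $\Gamma$ and satisfies $H\cap X\subseteq K_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Walks.} Choose a vertex in each constant component, and let $\Omega$ be the disjoint union of the right $G$-sets $K\backslash G$ for the constant groups $K$ at these vertices. Constant paths from the chosen vertices assign a point of $\Omega$ to each vertex of $T$. Any other point can be made a vertex by attaching a constant path. So we may regard $T$ as the $G$-set $\Omega$, with a base point $\omega_0$ and finitely many parabolic edges between its points.

A \emph{walk} consists of steps from $\omega$ to $\omega g$, labelled $g$, and of crossings of parabolic edges. The group $H(\xi)$ is the set of labels of closed walks at $\omega_0$. Equivalently, it is the stabiliser of the class of $\omega_0$ under the $G$-invariant equivalence relation generated by $u\,\xi(e)\sim u'$, for all parabolic edges $e$ from $u$ to $u'$.

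\smallskip
\emph{Blocks.} For each $i$ consider the graph whose vertices are the $P_i$-orbits in $\Omega$ and whose edges are the parabolic edges of type $i$. Its components with at least one edge are the \emph{blocks}. Write $P_i$ additively. As $T$ is saturated, all points of a block have the same stabiliser $Q\leq P_i$. By Lemma~\ref{lem:cosets} we can compute the blocks, the groups $Q$, and the position of any given point in the orbits of a block.

Choose points $\omega_1,\ldots,\omega_a$, one in each orbit of a block. Choose also a spanning tree of the block. An invertible affine change of variables then replaces the edges of the block by edges from $\omega_1$ to $\omega_j$ with labels $t_j$, for $2\leq j\leq a$, and loops at $\omega_1$ with labels $y_1,\ldots,y_m$. This changes neither $\cH(T)$ nor the number of parabolic edges. Assume it has been done in every block, and put $t_1=0$.

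A walk \emph{in the block} uses only edges of the block and steps labelled in $P_i$. If it leads from $z=\omega_jq$ to $z'=\omega_{j'}q'$, its label $f$ satisfies
\begin{equation}\label{eq:label}
f\in t_{j'}-t_j+q'-q+\langle y_1,\ldots,y_m\rangle+Q.
\end{equation}

Let $E$ consist of $\omega_0$ and the endpoints of the parabolic edges. One can compute a finite set $Z\subseteq\Omega$ containing $E$ with the following property: if $\omega,\omega g\in E$, then $\omega v\in Z$ for every vertex $v$ of every geodesic from $1$ to $g$. Indeed, write $\omega=Ku$ and $\omega g=Ku'$ with fixed words $u,u'$ over $X$, so that $g=u^{-1}ku'$ with $k\in K$. Spelling $k$ geodesically gives a quasigeodesic with known constants. Now apply Theorem~\ref{thm:osin} and the relative quasiconvexity of $K$.

Let $B$ be as in Lemma~\ref{lem:long}(2). Call an instance \emph{generic} if $zf=z'$ whenever $z,z'\in Z$ and $f$ is the label of a walk in a block from $z$ to $z'$ with $\abs{f}_X\leq B$.

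\smallskip
\emph{Non-generic instances.} There are finitely many choices of a block, points $z=\omega_jq$ and $z'=\omega_{j'}q'$ of $Z$ in it, and $f\in P_i$ with $\abs{f}_X\leq B$ and $zf\neq z'$. For each choice we define members of $\cR(T)$ which account for all instances satisfying \eqref{eq:label}.

Suppose $j\neq j'$. By symmetry we may assume $j'\neq1$. Delete the edge labelled $t_{j'}$ and add a constant edge from $z$ to $z'$ labelled $f$. An instance of the new template generates the same relation as the instance of $T$ with $t_{j'}=t_j+q+f-q'$. Changing $t_{j'}$ by an element of $\langle y_1,\ldots,y_m\rangle+Q$ does not affect this relation. So the new template accounts for all instances satisfying \eqref{eq:label}.

Suppose $j=j'$. Then $f_0=f+q-q'$ is non-zero in $P_i/Q$, and \eqref{eq:label} says that $f_0$ lies in the image of $\langle y_1,\ldots,y_m\rangle$. This requires $m\geq1$. After applying an element of $\mathrm{GL}_m(\Z)$ to the $y_l$, which preserves the group they generate, $f_0$ is a multiple of $y_m$ in $P_i/Q$. A non-zero element of a finitely generated abelian group is a multiple of only finitely many elements, and these can be listed. For each of them, replace the last loop by a constant loop labelled by a representative.

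All these templates satisfy condition 1.

\smallskip
\emph{Generic instances.} Let $\xi$ be generic and $h\in H=H(\xi)$. Write
\[
h=g_0p_1g_1\ldots p_kg_k
\]
as the label of a closed walk at $\omega_0$. Here each $g_j$ is a step between points of $E$, each $p_j$ labels a walk in a block, and $k$ is minimal. If $p_j$ and $p_{j+1}$ both have type $i$, then $g_j\notin P_i$, since otherwise the two walks could be merged.

Spell each $g_j$ by a geodesic word. If its first letter is a $\cP$-letter of the type of $p_j$, absorb that letter into $p_j$. If its last letter is a $\cP$-letter of the type of $p_{j+1}$, absorb it into $p_{j+1}$. By the previous remark no letter is claimed twice. We obtain
\[
h=W_0p'_1W_1\ldots p'_kW_k,
\]
where the $W_j$ are geodesic and $p'_j$ labels a walk in a block between points $z,z'\in Z$. If $\abs{p'_j}_X\leq B$, then $zp'_j=z'$ by genericity. Then $g_{j-1}p_jg_j$ is a single step, which contradicts minimality.

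In a geodesic, a $\cP$-edge of type $i$ in the $P_i$-coset of the initial vertex must be the first edge, and likewise at the other end. So $p'_j$ is connected to no edge of $W_{j-1}$ or $W_j$. It is not connected to $p'_{j+1}$ either, by the remark on $g_j$. Hence the path is $B$-reduced. By Lemma~\ref{lem:long} it is a $(\lambda,c)$-quasigeodesic, and $h\in X$ forces $k=0$, that is $h\in K_0$.

Finally, every vertex of this path is the label of a walk from $\omega_0$ to a point of $Z$. Each point of $Z$ is joined to $\omega_0$ by a fixed walk, whose label has $d$-length bounded computably and independently of $\xi$. So the path, and with it every geodesic from $1$ to $h$, stays within a computable distance $\nu$ of $H$.
\end{proof}

Free edges are eliminated by a Nielsen argument, which needs one more estimate.

\begin{lemma}\label{lem:displacement}
From $\nu$ one can compute $C$ such that $d(y,H)\leq d(y,hy)+C$ whenever $H$ is $\nu$-quasiconvex in $\Gamma$, $1\neq h\in H$ and $y\in G$.
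\end{lemma}

\begin{proof}
Let $s\mapsto y_s$ be a shortest geodesic from $H$ to $y$, so that $d(y_s,H)=s$. For $f\in H$ we claim that
\begin{equation}\label{eq:fix}
\nu+2\delta<s<t-d(y_t,fy_t)-2\delta\quad\Longrightarrow\quad d(y_s,fy_s)\leq4\delta.
\end{equation}
Consider the quadrilateral $y_0,y_t,fy_t,fy_0$. Comparing distances to $H$ shows that $y_s$ is not $2\delta$-close to $[y_0,fy_0]$ or to $[y_t,fy_t]$. So it is $2\delta$-close to some $fy_{s'}$. Then $\abs{s-s'}\leq2\delta$, which proves the claim.

Let $N=N(4\delta)$, $R=R(4\delta)$ and $C=\nu+R+4\delta N+6\delta+1$. Suppose $d(y,H)>d(y,hy)+C$. By \eqref{eq:fix}, $h$ moves $y_t$ by at most $4\delta$ for $t=C-2\delta$. So $1,h,\ldots,h^N$ move $y_t$ by at most $4\delta N$. By \eqref{eq:fix} again, they move $y_s$ by at most $4\delta$ for all $s$ in an interval of length $R+1$. This contradicts Lemma~\ref{lem:acyl}.
\end{proof}

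The next statement is a version of a theorem of Kapovich and Weidmann \cite{KW04} with computable constants. The proof uses the graph moves of Arzhantseva and Ol'shanskii \cite{AO}; see also \cite{WW,LM}.

\begin{proposition}\label{prop:free}
From $k,r,\nu$ one can compute $D$ with the following property. Let $H_0,\ldots,H_k$ be $\nu$-quasiconvex in $\Gamma$, and let $H_0\neq G$. Suppose that
\[
G=\langle g_0H_0g_0^{-1},\ldots,g_kH_kg_k^{-1},x_1,\ldots,x_r\rangle
\]
for some $g_j,x_l\in G$ with $g_0=1$. Then these elements can be chosen so that $d(g_j,g_{j'})\leq D$ for some $j\neq j'$, or so that $r\geq1$ and $x_r$ is conjugate to an element $w$ with $\abs{w}\leq D$.
\end{proposition}

\begin{proof}
A \emph{carrier} is a finite connected graph of first Betti number at most $r$, with edges labelled in $X\sqcup\cP$ and with marked vertices $v_0,\ldots,v_k$, which need not be distinct. A walk follows edges and may insert an element of $H_j$ at $v_j$. By assumption there is a carrier in which every element of $G$ labels a closed walk at $v_0$. Choose one, $\Delta$, with as few edges as possible.

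Every spanning tree of $\Delta$ yields a choice of the $g_j$ and $x_l$. If the Betti number is less than $r$, take $x_r=1$. If $\Delta$ has an embedded cycle of length at most $D$, choose a tree containing all but one of its edges. If $v_j$ and $v_{j'}$ are at distance at most $D$ for some $j\neq j'$, choose a tree containing a shortest path between them. In these cases we are done, so assume that none of them occurs.

By minimality, all leaves of $\Delta$ are marked. So $\Delta$ has at most $2r+k-1$ vertices of degree at least $3$. Hence every embedded path is a concatenation of at most $e=2r+2k+1$ \emph{segments}, i.e.\ paths whose interior vertices are unmarked and of degree $2$.

Let $w=w_1\rho w_2$ be a walk with label $g$, where $\rho$ is an embedded segment whose edges do not occur in $w_1$ or $w_2$. Remove $\rho$ and join the endpoints of $w$ by a new path spelling $g$ geodesically; if $g=1$, identify them. The result is a carrier with the same labels of closed walks at $v_0$. So $\ell(\rho)\leq\abs{g}$ by minimality. This has two consequences.
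\begin{enumerate}
\item[(a)] If a walk with label $g$ contains an embedded path $\pi$ and crosses each edge of $\pi$ only once, then $\ell(\pi)\leq e\abs{g}$.
\item[(b)] If an embedded path $\pi$ starts at $v_j$ and has label $y$, then $\ell(\pi)\leq e\,d(y,H_j)$. This follows from (a) by inserting an element of $H_j$ before $\pi$.
\end{enumerate}

Write a closed walk at $v_0$ as $h_0\pi_1h_1\ldots\pi_mh_m$, where the $\pi_l$ are non-trivial reduced paths between marked vertices, and the $h_l$ are insertions with $h_l\neq1$ for $0<l<m$. Every $\pi_l$ is longer than $D$. Spelling the $h_l$ geodesically gives a path $\gamma$ in $\Gamma$. We claim that every subpath $\sigma$ of length at most $D$ satisfies
\begin{equation}\label{eq:local}
\ell(\sigma)\leq17e^2d(\sigma)+4e(C+\nu),
\end{equation}
with $C$ from Lemma~\ref{lem:displacement}.

If $\sigma$ lies in some $\pi_l$, it is embedded in $\Delta$ and (a) applies. Otherwise $\sigma=\alpha\eta\beta$, where $\alpha$ is a terminal part of $\pi_l$, $\eta$ is a part of the geodesic for $h=h_l\in H_j$, and $\beta$ is an initial part of $\pi_{l+1}$. As $\eta$ is geodesic,
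\[
\ell(\sigma)\leq d(\sigma)+2\ell(\alpha)+2\ell(\beta).
\]
If $\beta$ is trivial, then $\ell(\alpha)\leq e(d(\sigma)+\nu)$ by (b) and quasiconvexity, and \eqref{eq:local} follows. The case of trivial $\alpha$ is symmetric.

Now let both be non-trivial, so that $\eta$ spells $h\neq1$. In $\Delta$ write $\alpha^{-1}=\rho\alpha'$ and $\beta=\rho\beta'$ with $\rho$ maximal. Since $\Delta$ has no cycle of length at most $D$, the paths $\rho,\alpha',\beta'$ are embedded and have no edges in common. By (a), $\ell(\alpha')$ and $\ell(\beta')$ are at most $e\,d(\sigma)$. The label $y$ of $\rho$ therefore satisfies $d(y,hy)\leq(2e+1)d(\sigma)$. By (b) and Lemma~\ref{lem:displacement},
\[
\ell(\rho)\leq e\bigl((2e+1)d(\sigma)+C\bigr).
\]
Thus $\ell(\sigma)\leq(8e^2+8e+1)d(\sigma)+4eC$, which proves \eqref{eq:local}.

The constants in \eqref{eq:local} do not depend on $D$. Let $l_0,\lambda,c$ be their local-to-global constants, and set $D=l_0$. If $m\geq1$, then $\ell(\gamma)>\lambda+c$, so $d(\gamma)>1$. Hence every element of $X$ is the label of a walk with $m=0$. This gives $H_0=G$, a contradiction.
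\end{proof}

It remains to treat constant groups which are not relatively quasiconvex.

\begin{lemma}\label{lem:fibre}
There is a semi-algorithm which, given a template $T$, halts exactly when some constant group of $T$ is a virtual fibre. It then decides whether $G\in\cH(T)$.
\end{lemma}

\begin{proof}
In the definition of a virtual fibre $K$ we may take $G_0$ normal in $G$. Enumerate normal subgroups $G_0$ of finite index, epimorphisms $\varphi\colon G_0\to\Z$, elements $t$ with $\varphi(t)=1$, and finitely generated subgroups $J\leq K\cap\ker\varphi$. Search for equalities showing that $tJt^{-1}=J$ and $G_0=\langle J,t\rangle$. They exist exactly when $J=\ker\varphi$. Do this for the constant groups $K$ at all vertices in parallel.

Suppose the search succeeds. Moving the base vertex only conjugates $H(\xi)$, so we may assume $\ker\varphi\leq H(\xi)$ for all $\xi$. Then $H(\xi)=G$ if and only if $H(\xi)$ maps onto $G/G_0$ and $\varphi(H(\xi)\cap G_0)=\Z$.

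There are finitely many possibilities for the images of the labels in $G/G_0$, and these decide the first condition. Fix one. Write $\xi(e)=u_ec_e$, where $c_e$ is a fixed representative and $u_e$ ranges over $G_0$ or $G_0\cap P_i$. The Reidemeister--Schreier method gives closed paths in $T$, independent of the $u_e$, whose labels generate $H(\xi)\cap G_0$. Each label is a product of conjugates of the $u_e^{\pm1}$ by constants, times a constant in $G_0$. So the vector of their $\varphi$-values ranges over a computable coset of a subgroup of some $\Z^m$. By \cite[Prop.~4.2]{FL} it is decidable whether such a coset contains a vector whose entries generate $\Z$.
\end{proof}

\section{Images}\label{sec:images}

This section proves Theorem~\ref{thm:images}. The recursion follows the construction of Makanin--Razborov diagrams \cite{Groves2}; for algorithmic work on these over hyperbolic groups see \cite{KMT}. The shortening argument proceeds by contradiction and yields no bounds. It uses only a recursive list of first-order properties of $G$, however, so its conclusion can be found by searching for a formal proof.

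Let $F$ be the free group on a finite set $S$. For a finite set $\Sigma\subseteq F$ let
\[
V=V(\Sigma)=\{h\in\Hom(F,G)\mid h(\Sigma)\subseteq\{1\}\},\qquad L=F\Big/\bigcap_{h\in V}\ker h.
\]
By Theorem~\ref{thm:basic} the word problem of $L$ is decidable. Put $\norm{h}=\sum_{s\in S}\abs{h(s)}$. Two kinds of finite objects are needed.

\begin{definition}
A \emph{move} consists of $c,c'\in F$ and words $m_s,m'_s$, for $s\in S$, in the letters $S$ and one more letter. For $z\in G$ define $h^z$ by $h^z(s)=m_s(h(S),z)$. It is required that for all $h\in V$ with $h(c)\neq1$, and all $z$ commuting with $h(c)$,
\[
h^z\in V,\qquad h^z(c')=h(c),\qquad m'_s(h^z(S),z)=h(s)\quad(s\in S).
\]

A \emph{family} consists of a template $T$ without free edges, closed paths $\gamma_s$ at its base vertex for $s\in S$, and an element $u_b\in F$ for each member $b$ of a basis of $\pi_1(T)$. For an instance $\xi$ let $h_\xi(s)$ be the label of $\gamma_s$. It is required that for all $\xi$ we have $h_\xi\in V$, and $h_\xi(u_b)$ is the label of $b$ for every $b$.
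\end{definition}

For a move and $z\in\langle h(c)\rangle$ we have $h^z(F)=h(F)$. For a family we have $h_\xi(F)=H(\xi)$. Both requirements are universal sentences with constants, because $P_i$ is the centraliser of $a_i$. So all moves and families can be enumerated. Every automorphism $\alpha$ of $L$ gives a move with $h^z=h\circ\alpha$, in which $z$ does not occur and $c$ is arbitrary.

Consider the first-order language with a sort for $G$, a sort for $(\Z,+,<,0,1)$, constants for $X$, the function $\abs{\cdot}$, and a binary relation written $z\in\langle c\rangle$. Let $\mathcal{T}$ be the theory with the following axioms.
\begin{enumerate}
\item[(A1)] All universal sentences of group theory with constants that hold in $G$.
\item[(A2)] The axioms of Presburger arithmetic.
\item[(A3)] $d(x,y)=\abs{x^{-1}y}$ is a metric satisfying the four-point inequality with constant $\delta$. If $0\leq t\leq d(x,y)$, there is $w$ with $d(x,w)=t$ and $d(w,y)=d(x,y)-t$. We have $\abs{g}\leq1$ exactly when $g\in X\cup\{1\}$ or $g$ commutes with some $a_i$.
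\item[(A4)] The two statements of Lemma~\ref{lem:shift}, with $r$ a quantified variable. Moreover $1\in\langle c\rangle$, and $z\in\langle c\rangle$ implies $[z,c]=1$.
\end{enumerate}
These axioms are true in $G$ and can be enumerated. In a model of $\mathcal{T}$, denote the group by $G^*$ and the centraliser of $a_i$ by $P_i^*$. By (A1), $G^*$ is torsion-free and CSA and contains $G$, and $P_i^*$ is abelian. Let $V^*$ be the set of solutions of $\Sigma$ in $G^*$. A value of $\abs{\cdot}$ is \emph{finite} if it is an ordinary integer.

\begin{lemma}\label{lem:bounded}
Let $h\in V^*$ with $\norm{h}$ finite. Then there are a family and a labelling $\xi$ of its parabolic edges in the respective groups $P_i^*$ such that $h=h_\xi$.
\end{lemma}

\begin{proof}
By (A3), $H=h(F)$ lies in $\hat G=\langle G,P_1^*,\ldots,P_n^*\rangle$. We claim that $\hat G$ is the fundamental group of the star of groups with centre $G$, leaves $P_i^*$ and edge groups $P_i$. Let $g_0p_1g_1\ldots p_kg_k$ be a reduced word with $k\geq1$. That is, $g_j\in G$ and $p_j\in P_{i_j}^*\setminus P_{i_j}$, and $g_j\notin P_{i_j}$ if $i_j=i_{j+1}$. Spell the $g_j$ over $X$. By Lemma~\ref{lem:long}(1), the word is non-trivial in $G$ whenever each $p_j$ is replaced by an element of $P_{i_j}$ outside a certain finite set. This is a universal sentence. It therefore holds in $G^*$, which proves the claim.

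Also, $P_i^*/P_i$ is torsion-free. Indeed, by (A1) an element of $P_i$ with an $m$-th root in $P_i^*$ has one in $P_i$, and roots in $P_i^*$ are unique.

The finitely generated group $H$ acts cocompactly on a subtree of the Bass--Serre tree which contains the vertex fixed by $G$. By \cite{Bass}, $H$ is the fundamental group of a finite bipartite graph of groups of the following form.
\begin{itemize}
\item The vertex groups are subgroups $K_v\leq G$ and $J_w\leq P_i^*$, where $i$ depends on $w$.
\item An edge $e$ from $v$ to $w$ has edge group $J_w\cap P_i$ and a label $g_ex_e$, with $g_e\in G$ and $x_e\in P_i^*$. The edge group embeds in $J_w$ by inclusion and in $K_v$ by conjugation with $g_e$.
\item The isomorphism to $H$ multiplies labels and vertex group elements along closed paths.
\end{itemize}
The edge groups are finitely generated, hence so are the vertex groups. Therefore $J_w=(J_w\cap P_i)\oplus\Z^{m_w}$.

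Build a template $T$ as follows. At $v$ attach constant loops generating $K_v$. At $w$ attach constant loops generating $J_w\cap P_i$, and $m_w$ parabolic loops of type $i$. Replace $e$ by a constant edge labelled $g_e$ followed by a parabolic edge of type $i$. The $x_e$ and bases of the groups $\Z^{m_w}$ form a labelling $\xi$, which induces an epimorphism $\pi_1(T)\to H$.

As the $P_i$ are abelian, every instance $\xi'$ of $T$ in $G$ respects the relations of the graph of groups. So its label map $\pi_1(T)\to G$ factors through $H$. Choose $\gamma_s$ mapping to $h(s)$, and choose $u_b$ such that $h(u_b)$ is the image of $b$ in $H$. Then $h_{\xi'}$ factors through $h$, so it lies in $V$, and it sends $u_b$ to the label of $b$. These data form a family, and $h=h_\xi$.
\end{proof}

For homomorphisms of infinite length we use the structure theory of real trees.

\begin{theorem}[Guirardel \cite{Guirardel}, Rips--Sela \cite{RS}]\label{thm:rips}
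Let $L$ be a torsion-free CSA group with finite generating set $S$ which is neither abelian nor a non-trivial free product. Let $L$ act minimally and without global fixed point on an $\R$-tree $(Y_0,\bar d)$. Suppose that arc stabilisers are abelian, tripod stabilisers are trivial, and an arc with non-trivial stabiliser has the same stabiliser as each of its subarcs. Then $Y_0$ is simplicial, or for each $o\in Y_0$ there is an automorphism $\alpha$ of $L$ with
\[
\sum_{s\in S}\bar d(o,\alpha(s)o)<\sum_{s\in S}\bar d(o,so).
\]
\end{theorem}

Indeed, by the Main Theorem of \cite{Guirardel}, $Y_0$ is a graph of actions with simplicial, surface and axial components. The surface components have trivial kernel, and the stabiliser of an axial component is soluble, hence abelian. If there is a surface or axial component, a translate of it meets some $[o,so]$ in an arc. Then $\alpha$ is provided by the shortening theorems for these components (\cite[\S5]{RS}, \cite[\S4]{RW}).

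\begin{proposition}\label{prop:certificate}
Suppose $L$ is neither abelian nor a non-trivial free product. Then there are a finite set $U\subseteq F$ of elements non-trivial in $L$, finitely many moves and finitely many families such that $\mathcal{T}$ proves the following sentence. Every solution $h$ of $\Sigma$ satisfies one of these conditions:
\begin{enumerate}
\item[(a)] $h(u)=1$ for some $u\in U$;
\item[(b)] $\norm{g^{-1}hg}<\norm{h}$ for some $g$;
\item[(c)] for one of the moves, $h(c)\neq1$ and $\norm{h^z}<\norm{h}$ for some $z\in\langle h(c)\rangle$;
\item[(d)] $h=h_\xi$ for one of the families and some $\xi$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose not. By the completeness and compactness theorems there is an $\aleph_1$-saturated model of $\mathcal{T}$ with some $h\in V^*$ which fails (b), fails (a) for all $u$ non-trivial in $L$, fails (c) for all moves, and fails (d) for all families. By (A1) and the failure of (a), $h$ induces an embedding $L\to G^*$. We identify $L$ with its image. By Lemma~\ref{lem:bounded}, $\norm{h}$ is infinite.

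\smallskip
\emph{The tree.} Let $G'\geq L$ be the group of all $g\in G^*$ such that $\abs{g}\leq m\norm{h}$ for some ordinary integer $m$. On $G'$ define the real pseudometric
\[
\bar d(x,y)=\inf\{a/b\mid a,b\text{ positive integers},\ b\,d(x,y)\leq a\norm{h}\}.
\]
Its metric quotient $Y$ is $0$-hyperbolic by (A3), and geodesic by (A2), (A3) and saturation. So $Y$ is an $\R$-tree, on which $G'$ acts isometrically.

Let $o$ be the class of $1$. As (b) fails, the function $y\mapsto\sum_s\bar d(y,sy)$ attains its minimum at $o$, where its value is $1$. Hence $L$ has no global fixed point. The point $o$ lies in the minimal $L$-invariant subtree $Y_0$, since otherwise moving it slightly towards $Y_0$ would decrease the sum.

By (A4), arc stabilisers are abelian and tripod stabilisers are trivial. Suppose $c\neq1$ fixes an arc and $g$ fixes a subarc. Then $g$ commutes with $c$, so it preserves the fixed set of $c$. This set contains no tripod, so it is an interval, and $g$ fixes it pointwise. Thus Theorem~\ref{thm:rips} applies. An automorphism as in that theorem would give a move satisfying (c). Hence $Y_0$ is simplicial.

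\smallskip
\emph{The twist.} Choose an arc $I=[x,y]$ in the interior of an edge of $Y_0$ which contains neither the midpoint of the edge nor a translate of $o$. Its translates are equal or disjoint, and they define a one-edge splitting of $L$ over the abelian stabiliser $E$ of $I$. Remove the interiors of these translates. After translating $I$ and renaming its ends, $x$ lies in the component $C_0$ of $o$. Let $C_1$ be the component of $y$, and let $L_0,L_1$ be the stabilisers of $C_0,C_1$. Then either $L=L_0*_EL_1$, or $L=L_0*_E$ with a stable letter $t$ such that $C_1=tC_0$.

As $L$ is not cyclic and not a non-trivial free product, there is $1\neq c\in E$. By (A4) there is $z\in\langle c\rangle$, in the sense of the model, which lies in $G'$ and satisfies
\[
\bar d(x,z^{-1}y)\leq\tfrac12\bar d(x,y).
\]
The element $z$ commutes with $c$, hence with $E$. So there is a homomorphism $h^z\colon L\to G'$ which equals $h$ on $L_0$ and is given by $g\mapsto z^{-1}gz$ on $L_1$ in the first case, and by $t\mapsto z^{-1}t$ in the second.

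The same formulas define a homomorphism $L\to G$ for every $h'\in V$ with $h'(c)\neq1$ and every element of $G$ commuting with $h'(c)$. This homomorphism agrees with $h'$ on $c$, and twisting it by the inverse element returns $h'$. Writing each $s$ in terms of the splitting therefore exhibits the twist as a move.

Define an $h^z$-equivariant map $\psi$ from the union of the components to $Y$. It is the identity on $C_0$, and in the first case it is $z^{-1}$ on $C_1$. In both cases $\psi$ is isometric on each component, $\psi(x)=x$ and $\psi(y)=z^{-1}y$. If $[o,so]$ contains $n_s$ translates of $I$, it follows that
\[
\bar d(o,h^z(s)o)\leq\bar d(o,so)-\tfrac12n_s\bar d(x,y).
\]
By minimality some $n_s$ is positive. Hence $\norm{h^z}<\norm{h}$, which contradicts the failure of (c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:images}]
For each $\Sigma$ we compute templates describing the set $\{h(F)\mid h\in V\}$, which is closed under conjugation. To \emph{add a stalk} to a template means to join a new base vertex to the old one by a free edge. This replaces $\cH(T)$ by the set of all conjugates of its members.

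First decide whether $L$ is abelian. If it is, then $V=\Hom(\Z^m,G)$, where $m$ is the first Betti number of $\langle S\mid\Sigma\rangle$. For $m=0$ return a single vertex. For $m\geq1$ return a single free loop and, for each $i$, a rose of $m$ parabolic loops of type $i$ with a stalk.

If $L$ is not abelian, run the following two searches in parallel and use the first result.

\smallskip
\emph{Search 1.} Look for endomorphisms $r_1,r_2$ of $F$ and a word map $\mu$ from pairs of homomorphisms $F\to G$ to such homomorphisms, subject to the conditions below. Here $V_j=\{h\in V\mid hr_j=h\}$, which is the solution set of $\Sigma\cup\{r_j(s)s^{-1}\mid s\in S\}$.
\begin{itemize}
\item If $h\in V$, then $hr_j\in V_j$ for $j=1,2$, and $\mu(hr_1,hr_2)=h$.
\item If $h_1\in V_1$ and $h_2\in V_2$, then $\mu(h_1,h_2)\in V$ and $\mu(h_1,h_2)r_j=h_j$.
\item $V_1\neq V\neq V_2$.
\end{itemize}
These conditions are decidable. If $L$ is a non-trivial free product, they are met by lifts $r_j$ of the two retractions, with $\mu$ expressing $S$ in terms of $r_1(S)\cup r_2(S)$.

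If they hold, the images of the members of $V$ are exactly the groups $\langle h_1(F),h_2(F)\rangle$ with $h_j\in V_j$. Compute templates for $V_1$ and $V_2$ recursively, and return all wedges of one of each at their base vertices.

\smallskip
\emph{Search 2.} Enumerate the finite sets of non-trivial elements of $L$, of moves and of families, together with the consequences of $\mathcal{T}$, until a sentence as in Proposition~\ref{prop:certificate} has been proved. This happens if $L$ is not a non-trivial free product.

The sentence is then true in $G$. Given a member of $V$, choose $h\in V$ with conjugate image and $\norm{h}$ minimal. Then (b) and (c) fail, so (a) or (d) holds. Return the templates of the families with stalks added, together with the recursively computed templates for $\Sigma\cup\{u\}$ for all $u\in U$.

\smallskip
Each call makes finitely many recursive calls, and each of these has a strictly smaller solution set. Since $G$ is equationally Noetherian, the recursion terminates by K\"onig's lemma. Apply it to a presentation $\langle S\mid\Sigma\rangle$ of $A$.
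\end{proof}

\section{Algorithm}\label{sec:algorithm}

In this section $G$ is tame. In view of Theorem~\ref{thm:images}, it remains to decide whether a template has an instance which generates $G$.

Let $T$ have pieces $T_0,\ldots,T_k$, where $T_0$ contains the base vertex, and choose base vertices in the other pieces. Let $r$ be the first Betti number of the graph obtained by collapsing each piece to a point. Choosing a spanning tree in this graph shows that $\cH(T)$ consists of the groups
\begin{equation}\label{eq:normal}
\langle H_0,g_1H_1g_1^{-1},\ldots,g_kH_kg_k^{-1},x_1,\ldots,x_r\rangle,\qquad H_j\in\cH(T_j),\quad g_j,x_l\in G.
\end{equation}
So only the pieces and $r$ matter, and we write $T=[T_0,\ldots,T_k;r]$. The \emph{complexity} of $T$ is the pair $(k+2r,p)$, where $p$ is the number of parabolic edges. Complexities are ordered lexicographically.

A \emph{$D$-pattern} is a path of at most $D$ edges, each of which is parabolic or has a constant label in $X\cup\{1\}$. There are finitely many $D$-patterns, and every $w$ with $\abs{w}\leq D$ is the label of an instance of one of them.

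\begin{mainthm}
There is an algorithm which, given finite presentations of a group $A$ and of a tame toral group $G$, decides whether there is an epimorphism $A\to G$, and returns one if there is.
\end{mainthm}

\begin{proof}
Compute the templates of Theorem~\ref{thm:images}. For each of them, $T=[T_0,\ldots,T_k;r]$, the following recursive procedure decides whether $G\in\cH(T)$.

\begin{itemize}
\item Step 1:

Run the semi-algorithm of Theorem~\ref{thm:carstensen} on all constant groups, and in parallel that of Lemma~\ref{lem:fibre} on $T$. If the latter halts first, return its answer. If all constant groups are found to be relatively quasiconvex, go to step~2.

\item Step 2:

For each parabolic edge, of type $i$ say, use Lemma~\ref{lem:cosets} to intersect the constant groups at its two ends with $P_i$. If the intersections differ for some edge, attach constant loops generating both intersections at both of its ends, and go back to step~1. Otherwise $T$ is saturated; go to step~3.

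\item Step 3:

Apply Proposition~\ref{prop:parabolic} to every piece, and let $\nu$ be the largest of the constants obtained. Let $\cR$ be the set of templates obtained from $T$ by replacing one piece $T_j$ by a member of $\cR(T_j)$.

\item Step 4:

If $k=r=0$, test whether the constant group at the base vertex contains $X$, and answer yes if it does.

If $k+r\geq1$, compute $D$ from Proposition~\ref{prop:free} and add the following templates to $\cR$:
\begin{itemize}
\item the template $T_0$;
\item for all $j<j'$ and each $D$-pattern, the template in which $T_j$ and $T_{j'}$ are merged into one piece, based in $T_j$, by joining their base vertices with the pattern;
\item if $r\geq1$, for each $D$-pattern the template $[T_0,\ldots,T_k,W;r-1]$, where $W$ is the pattern closed up to a loop.
\end{itemize}

\item Step 5:

Apply the procedure to all members of $\cR$. Answer yes if one of them gives yes, and no otherwise.
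\end{itemize}

\emph{Termination.} Step~1 halts because $G$ is tame. Each return from step~2 strictly enlarges one of the finitely many subgroups of the $P_i$ considered there, and shrinks none of them. So there are only finitely many returns, and they leave the complexity unchanged. The templates from step~3 have the same value of $k+2r$ and fewer parabolic edges. Those from step~4 have a smaller value of $k+2r$. As $\cR$ is finite, the recursion terminates.

\smallskip
\emph{Correctness.} Step~2 does not change any $H(\xi)$, because the label of a parabolic edge of type $i$ commutes with $P_i$. By \eqref{eq:normal}, every $T'\in\cR$ satisfies $\cH(T')\subseteq\cH(T)$, except possibly $T_0$. Moreover $G\in\cH(T_0)$ implies $G\in\cH(T)$. So a positive answer is correct.

Conversely, suppose $G$ has the form \eqref{eq:normal}. If some $H_j$ belongs to $\cH(T')$ with $T'\in\cR(T_j)$, then $G$ arises from a template of step~3. Otherwise, by Proposition~\ref{prop:parabolic}, all $H_j$ are $\nu$-quasiconvex in $\Gamma$, and $H_0\cap X$ lies in the constant group at the base vertex.

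If $k=r=0$, then $H_0=G$ and step~4 answers yes. Let $k+r\geq1$. If $H_0=G$, then $G\in\cH(T_0)$. If not, Proposition~\ref{prop:free} allows us to assume that $g_j^{-1}g_{j'}$ for some $j<j'$, or a conjugate of $x_r$, has length at most $D$. Then $G$ arises from one of the other templates of step~4. By induction on the complexity the answer is yes.

\smallskip
If the answer is yes for some template of Theorem~\ref{thm:images}, enumerate the homomorphisms $h\colon A\to G$ and the words in the generators of their images. Stop when, for one $h$, every element of $X$ has appeared.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
It suffices to check that these groups are toral and tame. This is immediate for the third class. Limit groups are toral and locally relatively quasiconvex by \cite{Dahmani03}.

The group of an orientable hyperbolic $3$-manifold of finite volume is toral. By the tameness theorem \cite{Agol,CG} and the covering theorem \cite{Canary}, each of its finitely generated subgroups is geometrically finite or a virtual fibre. Geometrically finite subgroups are relatively quasiconvex \cite[Cor.~1.6]{Hruska}.

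In the case of infinite volume the group is abelian, or by Thurston's theorems it is isomorphic to a geometrically finite Kleinian group of infinite covolume whose cusps all have rank two. All finitely generated subgroups of such a group are geometrically finite \cite{Morgan}.
\end{proof}

\section{Discussion}\label{sec:discussion}

This section considers which assumptions on the target are needed, and what the algorithm costs.

\smallskip
Tameness enters only in step~1, but it cannot simply be dropped. The rank of a torsion-free hyperbolic group is not computable \cite{BMS}, so no algorithm decides in this generality whether a free loop template $[\,\cdot\,;r]$ has a generating instance. For an arbitrary toral group the procedure is still a correct partial algorithm. It can fail to halt only by meeting a constant group which is neither relatively quasiconvex nor a virtual fibre.

\smallskip
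Among $3$-manifold groups, the restriction to hyperbolic geometry avoids a number-theoretic difficulty. Given integer matrices $b^1,\ldots,b^m$ of size $p\times p$, let $A$ have generators $x_1,\ldots,x_p,y_1,\ldots,y_p$ and relators
\[
[x_i,x_j],\qquad[y_i,y_j],\qquad\prod_{i,j}[x_i,y_j]^{b^l_{ij}}\quad(1\leq l\leq m).
\]
A homomorphism from $A$ to the integral Heisenberg group is onto exactly when it is onto the abelianisation $\Z^2$. There the $x_i$ map to multiples $\alpha_iu$ of one vector and the $y_j$ to multiples $\beta_jv$ of another. So an epimorphism exists if and only if the equations $\sum b^l_{ij}\alpha_i\beta_j=0$ have a rational solution with $\alpha\neq0\neq\beta$. One may include the equations $\alpha_i\beta_j=\alpha_j\beta_i$. An algorithm for this single Nil-manifold group would therefore decide whether a system of integral quadratic forms has a common non-trivial rational zero. The present paper makes no claim about targets with Seifert pieces or with torsion.

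\smallskip
The reductions of Section~\ref{sec:templates} are explicit once the output of Theorem~\ref{thm:carstensen} is known. By contrast, Section~\ref{sec:images} relies on a search through formal proofs and gives no useful bound on the running time. A practical version would have to construct the moves directly from the abelian splittings of $L$. The search was preferred here because it needs neither a finite presentation of $L$ nor a computation of its JSJ decomposition.

\end{document}
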